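\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Matrix concentration at bounded degree:\\ an Ihara--Bass inequality for matrix martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_n$ be independent, centered Hermitian matrices of low rank and norm at most $R$, with matrix variance $\sigma^2$. Assume that the weak variance of their sum is polynomially small in the dimension. We prove that, with high probability,
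$$\pm\sum_i X_i\preceq (1+o(1))\Big((R+s)I+\frac1s\sum_i X_i^2\Big)\quad\text{for all } s\geq\max\{\sigma,CR\}.$$
No logarithm of the dimension appears. The summands may be as large as a constant fraction of $\sigma$, as they are in random graphs of bounded degree.

We give three applications. Bond percolation on any graph of polynomially large degree has a large core on which the adjacency matrix concentrates, even at constant expected degree. A random $k$-lift of any $n$-vertex graph of maximum degree $\Delta$ has all its new eigenvalues bounded by $2\sqrt{\Delta-1}+o(1)$, provided that $k\geq n^{\alpha}$ and $\Delta\geq C/\alpha^2$. Sample covariance matrices of large aspect ratio stay within the Marchenko--Pastur edges under a weak fourth moment condition.

All of these come from one inequality for matrix martingales, a variant of the matrix Freedman inequality whose leading term is exact.
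\end{abstract}

\section{Introduction}

Let $X=\sum_{i=1}^nX_i$ be a sum of independent, centered $d\times d$ Hermitian matrices with $\|X_i\|\leq R$. Write
$$\sigma^2\equiv\Big\|\sum_i\Ex X_i^2\Big\|,\qquad \sigma_*^2\equiv\sup_{\|u\|=\|v\|=1}\sum_i\Ex|u^*X_iv|^2$$
for its {\em matrix variance} and its {\em weak variance}. The matrix forms of the inequalities of Chernoff, Bernstein and Freedman \cite{AW,O1,T11,T12} show that, with high probability,
\begin{equation}\label{eq:classical}\|X\|=O\big(\sigma\sqrt{\ln d}+R\ln d\big).\end{equation}
Oliveira \cite{O1} proved the matrix Freedman inequality and used it to show that the matrices of a random graph with independent edges concentrate once the degrees exceed a logarithm. At the end of his paper he asked, in substance, the following.

\begin{question}\label{q:main}When can the dimension be removed from such bounds? Does some variant of the matrix Freedman inequality give the sharp estimates of F\"uredi and Koml\'os \cite{FK} and of Feige and Ofek \cite{FO}? In general sparse models, where concentration fails, is there a large ``core'' on which it survives?\end{question}

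The first logarithm in \eqref{eq:classical} can now be removed for many Gaussian matrices. This is the intrinsic freeness theory of Bandeira, Boedihardjo and van Handel \cite{BBvH}, sharpened in \cite{BKNPW}. Brailovskaya and van Handel \cite{BvH} and Tropp \cite{T26} transfer such bounds to general sums, at the price of an error of order at least $R\ln d$. A graph of degree $\Delta$ has $R=1$ and $\sigma\approx\sqrt\Delta$, so these results are sharp only when $\Delta$ exceeds a power of $\ln d$. No Gaussian comparison can reach bounded degrees, because there even the limiting spectrum differs from the Gaussian one.

Sparser matrices have therefore been treated one class at a time. For independent entries there are sharp norm bounds \cite{BavH,LvHY,Mel} and a core theorem \cite{LLV}. At bounded degree, exact results are known for regular graphs \cite{Fri,Bor,CGTV}, lifts of a fixed graph \cite{BC} and inhomogeneous random graphs \cite{BLM,SM}. Most of the proofs count non-backtracking paths, and all of them use the structure of the model.

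Our first result is a general inequality for this regime. It assumes nothing about the entries of the summands. We write $Q\equiv\sum_iX_i^2$ for their {\em square function}.

\begin{theorem}[Loosely stated]\label{thm:intro}Suppose that $n\leq d^{O(1)}$, that each $X_i$ has rank at most $r$, and that $\sigma_*\sqrt r\leq d^{-\Omega(1)}(\sigma+R)$. There is a constant $C$, depending only on the two exponents, such that with high probability
$$\pm X\preceq(1+o(1))\Big((R+s)I+\frac Qs\Big)\quad\text{for all }s\geq\max\{\sigma,CR\}.$$
In particular, $\|X\|\leq(1+o(1))\big(R+2\max\{\|Q\|^{1/2},\sigma,CR\}\big)$.\end{theorem}

The precise statement is Theorem~\ref{thm:indep}. By symmetrization, $\Ex\|X\|$ is always at least a constant multiple of $\Ex\|Q\|^{1/2}$. For this class of sums, then, the dimension affects the order of the norm only through $Q$, which plays the role of the degree matrix of a graph. Since the bound holds in the semi-definite order, it also produces a core, namely the subspace on which $Q$ is not too large. This answers Question~\ref{q:main} for sums with small $\sigma_*\sqrt r$.

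\subsection{A new martingale inequality}

Theorem~\ref{thm:intro} follows from a sharper inequality that needs neither independence nor centering. Let $\mu$ be a finite measure on the non-zero $d\times d$ Hermitian matrices, with total mass $|\mu|$. Let $Y_1,\dots,Y_n$ be random Hermitian matrices adapted to a filtration $(\sF_k)$. We say that they are {\em dominated by $\mu$} if there are constants $c_k\geq0$ with $\sum_kc_k\leq1$ such that, almost surely,
\begin{equation}\label{eq:dom}\Pr(Y_k\in\mathcal A\mid\sF_{k-1})\leq c_k\,\mu(\mathcal A)\quad\text{for all Borel sets $\mathcal A$ of non-zero matrices.}\end{equation}
We put
$$\sigma(\mu)^2\equiv\Big\|\int Y^2\,d\mu(Y)\Big\|,\qquad\sigma_*(\mu)^2\equiv\sup_{\|u\|=\|v\|=1}\int|u^*Yv|^2\,d\mu(Y).$$

\begin{theorem}[Ihara--Bass inequality for matrix martingales]\label{thm:main}Fix $\alpha\in(0,1]$ and $c>0$, and let $N$ be large enough in terms of $\alpha$ and $c$. Let $Y_1,\dots,Y_n$ be dominated by a measure $\mu$ that is carried by matrices of rank at most $r$ and norm at most $R$. Assume that $d\leq N$ and $|\mu|\leq N$, and let
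$$t\geq\max\Big\{\frac{20(c+3)}{\alpha}\,R,\ \ N^{\alpha}\sqrt r\,\sigma_*(\mu),\ \ \frac{\sigma(\mu)}{\ln N}\Big\}.$$
Set $\delta\equiv e^{-\sqrt{\alpha\ln N}/15}$. Then, with probability at least $1-N^{-c}$, for all $k\leq n$,
\begin{equation}\label{eq:main}\sum_{i\leq k}Y_i(tI+Y_i)^{-1}-\frac1t\sum_{i\leq k}\Ex[Y_i\mid\sF_{i-1}]\ \preceq\ I+\delta\Big(I+\frac1{t^2}\sum_{i\leq k}Y_i^2\Big).\end{equation}\end{theorem}

It is useful to compare this with the Laplace transform method of \cite{AW,O1,T11}. That method gives \eqref{eq:main} with $\ln(I+Y_i/t)$ in place of $Y_i(tI+Y_i)^{-1}$ and with a multiple of $(\ln d)I$ on the right. Thus passing from $\ln(1+y)$ to the slightly smaller function $y/(1+y)$ turns $\ln d$ into $1$.

The name comes from the case where each $Y_i$ is the adjacency matrix of one edge. If $A$ and $D$ are the adjacency and degree matrices of the resulting graph, then $Y_i^3=Y_i$ gives
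\begin{equation}\label{eq:IB}I-\sum_iY_i(tI+Y_i)^{-1}=\frac{(t^2-1)I-tA+D}{t^2-1}.\end{equation}
The numerator is the matrix in the Ihara--Bass formula \cite{Bass}, also called the Bethe Hessian \cite{SKZ}. For a $\Delta$-regular graph and $t=\sqrt{\Delta-1}$, its positivity on an eigenvector is exactly the Ramanujan bound $2\sqrt{\Delta-1}$. In this way Theorem~\ref{thm:main} implies the bipartite case of Friedman's theorem \cite{Fri} for large fixed degree. It also extends that theorem to lifts of base graphs whose size is polynomial in the number of sheets (Theorem~\ref{thm:lifts}). We know of no earlier general concentration inequality that is exact at bounded degree.

The proof counts no paths. We add the summands one at a time and follow an approximate inverse $G$ of the matrix in \eqref{eq:IB}. The basic update is $G\mapsto G+GYG$, which is a martingale step. The usual matrix Freedman inequality is then applied to quantities whose variance is so small that its dimension factor does no harm.

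Following an inverse through low-rank updates is the idea of the barrier method of Batson, Spielman and Srivastava \cite{BSS}, which was randomized in \cite{SV,CT}. Resolvents that evolve as martingales appear in the method of characteristics for Wigner matrices; see \cite{SW}. Self-normalized bounds obtained through the Ihara--Bass formula appear, for independent entries, in \cite{BBK}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:indep} deduces the result on independent sums from Theorem~\ref{thm:main}. Sections~\ref{sec:perc}, \ref{sec:lifts} and~\ref{sec:cov} treat bond percolation, random lifts and sample covariance matrices. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, which relies only on Section~\ref{sec:prelim}. Section~\ref{sec:final} discusses sharpness and the limits of our results.

\section{Preliminaries}\label{sec:prelim}

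\subsection{Matrix notation}

The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the operator norm of a matrix. We write $A\preceq B$ if $B-A$ is positive semi-definite. Functions of a Hermitian matrix, such as its positive part $A_+$ or the truncation $\min\{A,L\}$, are defined through the spectral theorem. The orthogonal projection onto the range of $Y$ is $P_Y$. If $\Gamma\succeq0$ and $P,P'$ are orthogonal projections, then
\begin{equation}\label{eq:CS}\|P\Gamma P'\|^2\leq\|P\Gamma P\|\,\|P'\Gamma P'\|\quad\text{and}\quad\|\Gamma P\|^2\leq\|\Gamma\|\,\|P\Gamma P\|.\end{equation}
Both follow on writing $\Gamma=\Gamma^{1/2}\Gamma^{1/2}$.

\subsection{Concepts from graph theory}

Let $e_1,e_2,\dots$ be the canonical basis. The adjacency matrix of the single edge $ab$ is $A_{ab}\equiv e_ae_b^*+e_be_a^*$ if $a\neq b$, and $A_{aa}\equiv e_ae_a^*$. For unit vectors $u,v$,
\begin{equation}\label{eq:edges}\sum_{a\leq b}|u^*A_{ab}v|^2\leq2.\end{equation}

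Let ${\sf G}$ be a multigraph without loops. A {\em $k$-lift} of ${\sf G}$ replaces each vertex by a {\em fibre} of $k$ vertices and each edge by a perfect matching between the two corresponding fibres. In the {\em random $k$-lift} these matchings are independent and uniform. The vectors that sum to zero on every fibre form an invariant subspace for the adjacency matrix of the lift. The eigenvalues on this subspace are called {\em new}.

\subsection{Probability with matrices}

Given $\mu$, define $S(W)\equiv\int YWY\,d\mu(Y)$. This map preserves the order $\preceq$. For $W\succeq0$,
\begin{equation}\label{eq:S}\|S(W)\|\leq\sigma(\mu)^2\|W\|\quad\text{and}\quad\|S(W)\|\leq\sigma_*(\mu)^2\tr W.\end{equation}
The second bound is the definition of $\sigma_*(\mu)$ when $W$ has rank one, and it extends by the spectral theorem.

We write $\Ex_{k-1}$ for $\Ex[\,\cdot\mid\sF_{k-1}]$. Let $\Phi$ be an $\sF_{k-1}$-measurable function with positive semi-definite values and $\Phi(0)=0$. Then \eqref{eq:dom} gives
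\begin{equation}\label{eq:dom2}\Ex_{k-1}\Phi(Y_k)\preceq c_k\int\Phi\,d\mu.\end{equation}

\section{Concentration of independent sums}\label{sec:indep}

Here is the precise form of Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:indep}Fix $\alpha\in(0,1]$ and $c\geq1$, and let $N$ be large enough in terms of $\alpha$ and $c$. Let $X_1,\dots,X_n$ be independent, centered $d\times d$ Hermitian matrices of rank at most $r$ and norm at most $R$, where $d,n\leq N$. Define
$$s_0\equiv\max\Big\{\sigma,\ \frac{60(c+3)}{\alpha}\,R,\ N^\alpha\sqrt r\,\sigma_*\Big\},\qquad\eta\equiv e^{-\sqrt{\alpha\ln N}/20}.$$
Then, with probability at least $1-N^{-c}$,
\begin{equation}\label{eq:indep}\pm X\preceq(1+\eta)\Big((R+s)I+\frac Qs\Big)\quad\text{for all }s\geq s_0.\end{equation}\end{theorem}

We record its consequences before giving the proof.

\begin{corollary}\label{cor:core}Let $\Pi_s$ be the projection onto the eigenvectors of $Q$ with eigenvalue at most $s^2$. On the event \eqref{eq:indep},
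$$\|\Pi_sX\Pi_s\|\leq(1+\eta)(2s+R)\quad\text{for all }s\geq s_0.$$
For each $s\geq\sigma$, the expected rank of $I-\Pi_s$ is at most $d\,e^{-(s-\sigma)^2/R^2}$. In particular, with probability at least $1-2N^{-c}$,
\begin{equation}\label{eq:norm}\|X\|\leq(1+\eta)\Big(R+2\max\big\{s_0,\ \sigma+R\sqrt{(c+1)\ln N}\big\}\Big).\end{equation}\end{corollary}

\begin{proof}The first claim is \eqref{eq:indep} compressed by $\Pi_s$. For the second, we use the estimate behind the matrix Chernoff bound \cite{T12}: for $\theta\geq0$,
$$\Ex\tr e^{\theta Q}\leq d\exp\big((e^{\theta R^2}-1)\sigma^2/R^2\big).$$
The rank of $I-\Pi_s$ is at most $e^{-\theta s^2}\tr e^{\theta Q}$. Choose $e^{\theta R^2}=s^2/\sigma^2$ and use $\ln y\geq1-1/y$ with $y=s/\sigma$. Finally, if $s$ is the maximum in \eqref{eq:norm}, then $\Pi_s=I$ with probability at least $1-N^{-c}$.\end{proof}

The bound \eqref{eq:norm} has the form $(2+o(1))\sigma+O(R\sqrt{\ln N})$ that is known for independent entries \cite{BavH,LvHY}. For Wigner matrices with bounded entries it gives the F\"uredi--Koml\'os value $(2+o(1))\sigma$. For the centered adjacency matrix of $G_{n,p}$ with $pn\geq\ln n$ it gives the Feige--Ofek bound $O(\sqrt{pn})$.

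\begin{proof}[Proof of Theorem~\ref{thm:indep}]Let $\pi$ be an independent uniform permutation of $\{1,\dots,n\}$. Put $Y_k\equiv X_{\pi(k)}$, and let $\sF_k$ be generated by $\pi(i)$ and $Y_i$ for $i\leq k$. Given $\sF_{k-1}$, the law of $Y_k$ is the average of the laws of the $n-k+1$ unused summands. Hence $\Ex_{k-1}Y_k=0$.

Let $h\equiv\sum_{j\leq n}1/j\leq1+\ln N$. Let $\mu$ be $h$ times the sum of the laws of the $X_i$, restricted to non-zero matrices. Then \eqref{eq:dom} holds with $c_k=1/(h(n-k+1))$, and
$$|\mu|\leq hn\leq N^2,\qquad\sigma(\mu)=\sqrt h\,\sigma,\qquad\sigma_*(\mu)=\sqrt h\,\sigma_*.$$
So for large $N$ and any fixed $s\geq s_0$, Theorem~\ref{thm:main} applies to $t=R+s$, with $N^2$ and $\alpha/3$ in place of $N$ and $\alpha$. The resulting $\delta$ satisfies $(1+\delta)^2\leq1+\eta$. Since $x=t\,\frac{x}{t+x}+\frac{x^2}{t+x}$, we obtain with probability at least $1-N^{-2c}$ that
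$$X\preceq(1+\delta)\,tI+\frac{\delta Q}{t}+\frac Qs\preceq(1+\delta)\Big((R+s)I+\frac Qs\Big).$$
The same holds for $-X$.

Take a union bound over the two signs and over the values $s=(1+\delta)^js_0\leq2Ns_0$ with $j\geq0$. There are at most $N/2$ such values. Rounding any $s\in[s_0,Ns_0]$ up to one of them costs a further factor $1+\delta$. For $s\geq Ns_0$ the claim is trivial, because $\|X\|\leq nR\leq s$.\end{proof}

\section{Application to bond percolation}\label{sec:perc}

Consider a random graph on $n$ vertices in which each edge $ij$ is present independently with probability ${\bf p}(i,j)$. Let $A$ be its adjacency matrix, $D$ its diagonal matrix of degrees, and $\Delta$ the largest expected degree.

\begin{theorem}\label{thm:perc}There is a universal constant $C$ with the following property. Fix $\alpha\in(0,1]$ and suppose that ${\bf p}(i,j)\leq n^{-\alpha}$ for all $i,j$. Then for large $n$, with probability at least $1-n^{-2}$,
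$$\pm(A-\Ex A)\preceq(1+o(1))\Big((1+s)I+\frac Ds\Big)\quad\text{for all }s\geq\max\{\sqrt\Delta,\,C/\alpha\}.$$\end{theorem}

\begin{proof}Let $I_{ij}$ be the indicator of the edge $ij$, and put $X_{ij}\equiv(I_{ij}-{\bf p}(i,j))A_{ij}$ for $i\leq j$. We may take $R=1$ and $r=2$. We have $\sigma^2\leq\Delta$, and $\sigma_*^2\leq2n^{-\alpha}$ by \eqref{eq:edges}. The matrix $Q$ is diagonal with entries $\sum_j(I_{ij}-{\bf p}(i,j))^2$, so $Q\preceq D+n^{-\alpha}\Delta I$. Apply Theorem~\ref{thm:indep} with $N=n^2$, $c=1$ and exponent $\alpha/4$.\end{proof}

For instance, percolate on an arbitrary graph ${\sf G}$ with parameter $p\leq n^{-\alpha}$. The expected degrees may be bounded. For $s$ as in the theorem, let $U$ be the set of vertices of degree at most $s^2$ in the percolated graph. The principal submatrix of $A-pA_{\sf G}$ indexed by $U$ then has norm at most $(1+o(1))(2s+1)$. By the Chernoff bound, the expected number of vertices outside $U$ is at most $ne^{-(s-\sqrt\Delta)^2}$. This is a core of the kind asked for in Question~\ref{q:main}.

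One may also keep all vertices and normalize, as in a regularized Laplacian:
$$\big\|(D+s^2I)^{-1/2}(A-pA_{\sf G})(D+s^2I)^{-1/2}\big\|\leq(1+o(1))\Big(\frac1s+\frac1{s^2}\Big).$$

This application is the closest to earlier work. The core theorem of Le, Levina and Vershynin \cite{LLV} has $n\max_{i,j}{\bf p}(i,j)$ in place of $\Delta$, which is much larger when ${\sf G}$ is sparse. Bounds of the present type can be extracted from \cite{BBK} when the probabilities are not too far above $\Delta/n$.

\section{Application to random lifts}\label{sec:lifts}

The next result uses both the martingale form of Theorem~\ref{thm:main} and its exactness.

\begin{theorem}\label{thm:lifts}Fix $\alpha\in(0,1]$ and an integer $\Delta\geq10^6/\alpha^2$. Let ${\sf G}$ be any multigraph without loops, with $n$ vertices and maximum degree at most $\Delta$, and let $k\geq n^\alpha$. Then, with probability $1-o(1)$, every new eigenvalue $\lambda$ of the random $k$-lift of ${\sf G}$ satisfies
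$$|\lambda|\leq2\sqrt{\Delta-1}+o(1).$$
The $o(1)$ terms tend to zero as $k\to\infty$, uniformly in ${\sf G}$.\end{theorem}

For a fixed base graph this is known, with no lower bound on $\Delta$ \cite{Fri,Bor,BC}. For arbitrary base graphs Oliveira \cite{O2} proved the bound $O(\sqrt{\Delta\ln(nk)})$. Brailovskaya and van Handel \cite{BvH} found the sharp constant when $\Delta$ exceeds a power of $\ln(nk)$. In Theorem~\ref{thm:lifts} the degree is bounded, while the base graph may be much larger than the number of sheets.

\begin{proof}Let $\mathcal E$ be the edge set of ${\sf G}$, which we assume to be non-empty. Put
$$\ell\equiv\lceil k/\sqrt{\ln k}\rceil,\qquad h\equiv\sum_{j\leq k|\mathcal E|}\frac1j=O(\ln k).$$
List the $k|\mathcal E|$ edges of the lift in an independent, uniformly random order. Let $\sF_i$ be generated by the first $i$ edges of the list, together with the base edges they lie over. For each $e\in\mathcal E$, call the last $\ell$ listed edges over $e$ {\em discarded}. Set $Y_i\equiv A_{ab}$ if the $i$-th edge is $ab$ and is not discarded, and $Y_i\equiv0$ otherwise.

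\smallskip\noindent{\em Domination.} Just before step $i$, let $J=k|\mathcal E|-i+1$ be the number of unlisted edges, and let $j_e$ of them lie over $e$. Their endpoints form sets $U_e,V_e$ of size $j_e$ in the two fibres of $e$. Given $\sF_{i-1}$, they form a uniform matching between $U_e$ and $V_e$. So each pair in $U_e\times V_e$ is listed next, as an edge over $e$, with probability $1/(Jj_e)$. It is kept only if $j_e>\ell$. Therefore \eqref{eq:dom} holds with $c_i=1/(hJ)$ and
$$\mu\equiv\frac h\ell\sum_{e\in\mathcal E}\ \sum_{(a,b)}\ (\text{unit mass at }A_{ab}),$$
where $(a,b)$ runs over the $k^2$ pairs with one vertex in each fibre of $e$. Here $R=1$ and $r=2$. Using \eqref{eq:edges},
$$|\mu|\leq\frac{hk^2n\Delta}\ell,\qquad\sigma(\mu)^2\leq\frac{hk\Delta}\ell=O\big((\ln k)^{3/2}\big),\qquad\sigma_*(\mu)^2\leq\frac{2h\Delta}\ell=O\Big(\frac{(\ln k)^{3/2}}k\Big).$$
For large $k$, Theorem~\ref{thm:main} thus applies to both $(Y_i)$ and $(-Y_i)$, with $N=k^{3/\alpha}$, $c=1$, exponent $\alpha/9$ and $t=\sqrt{\Delta-1}\geq720/\alpha$.

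Write $A'\equiv\sum_iY_i$ and $B\equiv\sum_i\Ex_{i-1}Y_i$. Since $\sum_iY_i^2\preceq\Delta I$, \eqref{eq:main} and \eqref{eq:IB} give, with probability $1-o(1)$,
\begin{equation}\label{eq:lift}\big\|A'-(1-t^{-2})B\big\|\leq\frac{t^2-1+\Delta}t+o(1)=2\sqrt{\Delta-1}+o(1).\end{equation}

\smallskip\noindent{\em The discarded edges and the conditional means.} Let $A$ be the adjacency matrix of the lift. Let $f$ be a real unit eigenvector, summing to zero on each fibre, for a new eigenvalue of largest modulus. We choose $f$ as a function of the lift alone. Condition on the lift, so that only the order is random. Each edge is discarded with probability $\ell/k$, hence
$$\Ex|f^*(A-A')f|\leq\Delta\ell/k=o(1).$$

Let $f_u$ be the restriction of $f$ to the fibre of $u$, and let $e=uv$. At a given step and given $j_e$, the set $U_e$ is a uniform subset of size $j_e$ of the fibre of $u$. As $f_u$ sums to zero, the second moment of $\sum_{a\in U_e}f(a)$ is at most $(j_e/k)\|f_u\|^2$. The same holds for $V_e$. Now
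$$f^*(\Ex_{i-1}Y_i)f=\sum_{e\,:\,j_e>\ell}\frac2{Jj_e}\Big(\sum_{a\in U_e}f(a)\Big)\Big(\sum_{b\in V_e}f(b)\Big).$$
The expected modulus of this is at most $\sum_{e=uv}(\|f_u\|^2+\|f_v\|^2)/(Jk)\leq\Delta/(Jk)$. Summing over the steps gives $\Ex|f^*Bf|\leq h\Delta/k=o(1)$.

By Markov's inequality and \eqref{eq:lift}, $|f^*Af|\leq2\sqrt{\Delta-1}+o(1)$ with probability $1-o(1)$.\end{proof}

\section{Application to sample covariance matrices}\label{sec:cov}

Our last example involves no graph.

\begin{theorem}\label{thm:cov}Fix $\alpha\in(0,1]$ and $\gamma\geq(240/\alpha)^2$. Let $a_1,\dots,a_n$ be independent copies of a random unit vector $a\in\C^d$ with
$$\Ex\,aa^*=I/d\quad\text{and}\quad\sup_{\|u\|=1}\Ex|u^*a|^4\leq d^{-1-\alpha}.$$
Suppose that $d\to\infty$ and $n/d\to\gamma$. Then, with probability $1-o(1)$, the spectrum of $W\equiv\sum_ia_ia_i^*$ lies within $o(1)$ of the interval $[(\sqrt\gamma-1)^2,(\sqrt\gamma+1)^2]$.\end{theorem}

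\begin{proof}The matrices $Y_i=a_ia_i^*$ are dominated by $n$ times their common law. For this measure $R=r=1$, $\sigma(\mu)^2=n/d$ and $\sigma_*(\mu)^2=O(d^{-\alpha})$. Apply Theorem~\ref{thm:main} to $(Y_i)$ and $(-Y_i)$ with $N=n$, $c=1$, exponent $\alpha/3$ and $t=\sqrt\gamma$. Since $\sum_iY_i^2=W$, we get
$$\frac W{t+1}-tI\preceq I+o(1)(I+W),\qquad-\frac W{t-1}+tI\preceq I+o(1)(I+W).$$
The first inequality gives the upper edge, and the second then gives the lower edge.\end{proof}

These are the edges found by Bai and Yin \cite{BY} for independent coordinates. Chafa\"{\i} and Tikhomirov \cite{CT} obtained them under tail bounds on all projections of $a$. Theorem~\ref{thm:cov} needs a large aspect ratio, but it allows the fourth moments to exceed their Gaussian size $d^{-2}$ by a factor $d^{1-\alpha}$.

\section{The Ihara--Bass inequality for matrix martingales}\label{sec:proof}

We prove a non-asymptotic statement. For a fixed accuracy, it only needs the weak variance to be smaller than a power of a logarithm.

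\begin{theorem}\label{thm:precise}Let $m\geq1$ be an integer, $q\geq1$, $K\geq\max\{256,4^m,q\}$ and $0<w\leq K^{-72m}$. Let $Y_1,\dots,Y_n$ be dominated by a measure $\mu$ that is carried by matrices of rank at most $r$ and norm at most $R$. Suppose that
$$R\leq\frac t{20q},\qquad\sqrt r\,\sigma_*(\mu)\leq wt,\qquad\sigma(\mu)^2\leq Kt^2.$$
Then \eqref{eq:main} holds for all $k\leq n$ with $\delta=2^{1-m}$, outside an event of probability at most
$$(m+3)\big(r|\mu|\,w^q+d^3e^{-K/2}\big).$$\end{theorem}

To obtain Theorem~\ref{thm:main}, assume as we may that $r\leq d$, and take
$$q=\frac{c+3}\alpha,\qquad w=N^{-\alpha},\qquad m=\Big\lfloor\frac{\sqrt{\alpha\ln N}}{10}\Big\rfloor,\qquad K=4^m.$$
Then $K^{72m}\leq e^{100m^2}\leq N^\alpha$, and $K$ grows faster than any power of $\ln N$. So for large $N$ the hypotheses hold, the failure probability is at most $N^{-c}$, and $2^{1-m}\leq e^{-\sqrt{\alpha\ln N}/15}$.

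\subsection{Preliminaries from matrix analysis}

The only probabilistic tool is a standard form of the matrix Freedman inequality \cite{AW,O1,T11}. We include the proof because we need the bound on the increments to be part of the event.

\begin{lemma}\label{lem:F}Let $W_1,\dots,W_n$ be adapted, bounded Hermitian matrices of size $d'$. Let $a\geq0$, $v>0$ and $c_k\geq0$, with $\sum_kc_k\leq1$. Suppose that
$$\Ex_{k-1}W_k\preceq c_kaI\quad\text{and}\quad\Ex_{k-1}W_k^2\preceq c_kvI.$$
Let $b,x>0$. The probability that for some $k$ we have both $W_1,\dots,W_k\preceq bI$ and $\lambda_{\max}(W_1+\dots+W_k)\geq a+x$ is at most
$$d'\min\Big\{\Big(\frac{ev}{bx}\Big)^{x/b},\ e^{-x^2/(2v+bx)}\Big\}.$$
If $0\preceq W_k\preceq bI$ always and $a>0$, the first hypothesis implies the second with $v=ab$.\end{lemma}

\begin{proof}Let $W_k'\equiv\min\{W_k,b\}$, $\theta>0$ and $g\equiv(e^{\theta b}-1-\theta b)/b^2$. For all real $y$ we have $e^{\theta\min\{y,b\}}\leq1+\theta y+gy^2$. Hence $\Ex_{k-1}e^{\theta W_k'}\preceq e^{c_k(\theta a+gv)}I$. By the Golden--Thompson inequality $\tr e^{A+B}\leq\tr(e^Ae^B)$, the process
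$$e^{-(c_1+\dots+c_k)(\theta a+gv)}\,\tr e^{\theta(W_1'+\dots+W_k')}$$
is a positive supermartingale that starts at $d'$. The maximal inequality bounds our probability by $d'e^{-\theta x+gv}$.

Put $u=bx/v$ and $\theta=b^{-1}\ln(1+u)$. The exponent becomes $-(v/b^2)((1+u)\ln(1+u)-u)$. It remains to note that $(1+u)\ln(1+u)-u$ is at least $u\ln(u/e)$ and at least $u^2/(2+u)$. The last claim follows from $W_k^2\preceq bW_k$.\end{proof}

The next lemma explains the function $y/(1+y)$. If $\Gamma$ is at most the identity on the range of $Y$, then the linear update $\Gamma\mapsto\Gamma+\Gamma Y\Gamma$ lowers $\Gamma^{-1}$ by at least $Y(I+Y)^{-1}$. If $\Gamma$ has an excess $Z$ on that range, a second order correction to the update makes up for it.

\begin{lemma}\label{lem:alg}Let $\Gamma\succ0$, let $Y$ be Hermitian with $\|Y\|\leq1/20$, and put $P=P_Y$. Suppose that $0\preceq Z\preceq P$, $0\leq\eps\leq1$ and
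$$P\Gamma P\preceq(1+\eps)P+Z.$$
Let $T\equiv Y+2YZY$. Then $\Gamma+\Gamma T\Gamma\succ0$ and
$$(\Gamma+\Gamma T\Gamma)^{-1}\preceq\Gamma^{-1}-Y(I+Y)^{-1}+2\eps Y^2.$$\end{lemma}

\begin{proof}The matrix $Y$ is invertible on its range. For Hermitian $W$ acting on that range with $\|W\|\leq3$, define $\phi(W)\equiv(Y^{-1}+W)^{-1}$, and extend it by zero. Then $\|\phi(W)\|\leq1/17$. The derivative of $\phi$ in the direction $H$ is $-\phi(W)H\phi(W)$, so $\phi$ reverses the order $\preceq$ on this convex set.

Let $T_0\equiv\phi(-Z)$. Summing a Neumann series gives
$$T_0=Y+YZ^{1/2}\big(I-Z^{1/2}YZ^{1/2}\big)^{-1}Z^{1/2}Y\preceq T.$$
Also $\|\Gamma^{1/2}T_0\Gamma^{1/2}\|\leq\|T_0\|\,\|P\Gamma P\|\leq3/17$. Hence $\Gamma+\Gamma T\Gamma\succeq\Gamma+\Gamma T_0\Gamma\succ0$. By the Woodbury identity and the monotonicity of $\phi$,
$$(\Gamma+\Gamma T\Gamma)^{-1}\preceq(\Gamma+\Gamma T_0\Gamma)^{-1}=\Gamma^{-1}-\phi(P\Gamma P-Z)\preceq\Gamma^{-1}-\phi((1+\eps)P).$$
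Finally, $\phi((1+\eps)P)=Y(I+(1+\eps)Y)^{-1}$, and for $|y|\leq1/20$,
$$\frac y{1+y}-\frac y{1+(1+\eps)y}=\frac{\eps y^2}{(1+y)(1+(1+\eps)y)}\leq2\eps y^2.$$
\end{proof}

\subsection{The proof}

We first describe the plan. We build a positive definite process $G_k$ by the update of Lemma~\ref{lem:alg}, truncating it at a level $L$. The theorem will be a restatement of $G_k^{-1}\succ0$. Because the weak variance is small, $G_k$ has almost no excess over the identity on a typical subspace of dimension $r$. On rare subspaces it does have an excess; in a graph, these lie near short cycles. Correcting for that excess creates a second generation of excess, smaller by a constant factor, and so on. We correct for $m$ generations and accept the next one as an error.

\begin{proof}[Proof of Theorem~\ref{thm:precise}]By scaling we may take $t=1$. We write $\sigma,\sigma_*$ for $\sigma(\mu),\sigma_*(\mu)$, and set
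$$L\equiv K^4,\qquad\theta_j\equiv wL^{3j+3}\quad(0\leq j\leq m).$$
Since $w\leq L^{-18m}$, we have $\sqrt w\leq L^{-3m-6}$. This gives
\begin{equation}\label{eq:num}4L^2w\leq\min\Big\{2^{-m-1},\frac1{20q}\Big\},\qquad8L^2\sum_{j=0}^m\theta_j\leq1,\qquad8L^2\theta_{m-1}\leq\frac{8\sqrt w}{L^4}.\end{equation}
Put $B_k\equiv\Ex_{k-1}Y_k$ and $P_k\equiv P_{Y_k}$. For unit vectors $u,v$, \eqref{eq:dom2} gives $|u^*B_kv|^2\leq c_k\sigma_*^2$. Hence $\|B_k\|\leq w$.

\medskip\noindent{\bf Step 1: the construction.} We define adapted Hermitian matrices $G_k$, $C_k$, $M_k$ and $Z_k^1,\dots,Z_k^m$, with $0\prec G_k\preceq LI$ and $C_k,Z_k^j\succeq0$. At time $0$ we take $G_0=I$ and all the others equal to zero. For an orthogonal projection $P$, write
$$Z_k^0(P)\equiv(PM_kP)_+,\qquad Z_k^j(P)\equiv PZ_k^jP\quad(1\leq j\leq m).$$
These are the generations of excess on the range of $P$. We use two notions of smallness.
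\begin{itemize}
\item $P$ is {\em good at time $k$} if $\|Z_k^j(P)\|\leq2^{-j-1}$ for $0\leq j\leq m$.
\item Time $k$ is {\em thin} if $\big\|\int YZ_k^j(P_Y)Y\,d\mu(Y)\big\|\leq\theta_j$ for $0\leq j\leq m$.
\end{itemize}
Let $\tau$ be the first $k\geq1$ such that time $k-1$ is not thin or $P_k$ is not good at time $k-1$. Set $\tau=n+1$ if there is no such $k\leq n$. This is a stopping time.

At every step $k$, including those with $k\geq\tau$, define
$$\Gamma_k\equiv(G_{k-1}^{-1}+B_k)^{-1},\qquad\Delta_k\equiv\Gamma_k(Y_k-B_k)\Gamma_k,\qquad M_k\equiv M_{k-1}+\Delta_k.$$
The matrix $\Gamma_k$ is $\sF_{k-1}$-measurable, and $0\prec\Gamma_k\preceq2LI$ because $w\leq1/(2L)$. So $M_k$ is a martingale.

If $k\geq\tau$, all the other matrices keep their previous values, and we set $V_k^j\equiv0$. If $k<\tau$, define
\begin{align*}
V_k^j&\equiv2\,\Gamma_kY_kZ_{k-1}^{j-1}(P_k)Y_k\Gamma_k,&Z_k^j&\equiv Z_{k-1}^j+V_k^j\qquad(1\leq j\leq m),\\
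T_k&\equiv Y_k+2\sum_{j=0}^{m-1}Y_kZ_{k-1}^j(P_k)Y_k,&G_k^+&\equiv\Gamma_k+\Gamma_kT_k\Gamma_k,\\
G_k&\equiv\min\{G_k^+,L\},&C_k&\equiv C_{k-1}+G_k^+-G_k.
\end{align*}
Step 2 shows that $G_k^+\succ0$, so the recursion is well defined.

\medskip\noindent{\bf Step 2: deterministic consequences.} For $W\prec I$ we have $(I-W)^{-1}\succeq I+W$. Taking $W=\Gamma_k^{1/2}B_k\Gamma_k^{1/2}$ gives
\begin{equation}\label{eq:mean}\Gamma_k\preceq G_{k-1}-\Gamma_kB_k\Gamma_k.\end{equation}
For $k<\tau$ it follows that $G_k^+\preceq G_{k-1}+\Delta_k+\sum_jV_k^j$. By induction,
\begin{equation}\label{eq:inv}G_k+C_k\preceq I+M_k+\sum_{j=1}^mZ_k^j\qquad(k<\tau).\end{equation}
Combining \eqref{eq:mean} with \eqref{eq:inv} at time $k-1$, we get for every projection $P$
\begin{equation}\label{eq:comp}P\Gamma_kP\preceq(1+4L^2w)P+\sum_{j=0}^mZ_{k-1}^j(P)\qquad(k\leq\tau).\end{equation}
In particular,
\begin{equation}\label{eq:three}\|P\Gamma_kP\|\leq3\quad\text{if $k\leq\tau$ and $P$ is good at time $k-1$.}\end{equation}

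Let $k<\tau$. By \eqref{eq:comp} and \eqref{eq:num}, Lemma~\ref{lem:alg} applies to $\Gamma_k$ and $Y_k$ with $Z=\sum_{j<m}Z_{k-1}^j(P_k)$ and $\eps=2^{-m}$. It gives $G_k^+\succ0$ and
$$(G_k^+)^{-1}\preceq G_{k-1}^{-1}+B_k-Y_k(I+Y_k)^{-1}+2^{1-m}Y_k^2.$$
For $g>0$ we have $1/\min\{g,L\}\leq1/g+(g-L)_+/L^2$. Hence $G_k^{-1}\preceq(G_k^+)^{-1}+(C_k-C_{k-1})/L^2$. Summing over the steps and using $G_k^{-1}\succ0$, we find
\begin{equation}\label{eq:almost}\sum_{i\leq k}Y_i(I+Y_i)^{-1}-\sum_{i\leq k}B_i\preceq I+2^{1-m}\sum_{i\leq k}Y_i^2+\frac{C_k}{L^2}\qquad(k<\tau).\end{equation}
It remains to show that, with high probability, $\tau=n+1$ and $\|C_n\|\leq2^{-m}L^2$.

We will use two estimates on conditional moments. Let $P$ be a fixed projection of rank at most $r$ and $y$ a fixed vector. Sum $\Ex_{k-1}|x^*\Delta_ky|^2\leq c_k\sigma_*^2\|\Gamma_kx\|^2\|\Gamma_ky\|^2$ over an orthonormal basis of the range of $P$. This gives
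\begin{equation}\label{eq:weak}\Ex_{k-1}\|P\Delta_ky\|^2\leq16\,c_kw^2L^4\|y\|^2.\end{equation}
Next, $V_k^j$ vanishes unless time $k-1$ is thin, which is an $\sF_{k-1}$-measurable event. So \eqref{eq:dom2} gives
\begin{equation}\label{eq:Vmean}\Ex_{k-1}V_k^j\preceq8\,c_kL^2\theta_{j-1}\,I.\end{equation}

\medskip\noindent{\bf Step 3: all times are thin.} We start with the condition for $j=0$. For a $d\times d$ matrix $W$, define an operator $\sT(W):\C^d\to L^2(\mu;\C^d)$ by
$$(\sT(W)u)(Y)\equiv P_YWYu.$$
For Hermitian $A$ we have $\|A_+y\|\leq\|Ay\|$. So for a unit vector $u$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:T}\int u^*YZ_k^0(P_Y)Yu\,d\mu\leq\int\|Yu\|\,\|P_YM_kYu\|\,d\mu\leq\sigma\,\|\sT(M_k)\|.\end{equation}
The map $\sT$ is linear, so $\sT(M_k)$ is a martingale. All vectors $\sT(W)u$ lie in one subspace of dimension at most $d^3$, and we regard $\sT(W)$ as a map into that subspace.

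By \eqref{eq:weak} and $\sigma^2\leq K$, we have $\Ex_{k-1}\|\sT(\Delta_k)u\|^2\leq16c_kw^2L^4K\|u\|^2$. The adjoint is $\sT(\Delta_k)^*z=\int Y\Delta_kP_Yz(Y)\,d\mu$. By Cauchy--Schwarz and \eqref{eq:weak},
$$\Ex_{k-1}\|\sT(\Delta_k)^*z\|^2\leq\sigma^2\int\Ex_{k-1}\|P_Y\Delta_kP_Yz(Y)\|^2\,d\mu\leq16\,c_kw^2L^4K\|z\|^2.$$
For Hermitian $W$ we have $\|\sT(W)\|^2\leq\|S(W^2)\|$. Apply the second bound in \eqref{eq:S} to $\Gamma_kY_k\Gamma_k$, which has rank at most $r$, and the first to $\Gamma_kB_k\Gamma_k$. This gives
$$\|\sT(\Delta_k)\|\leq4wL^2+4wL^2\sqrt K\leq b,\qquad\text{where } b\equiv8wL^2\sqrt K.$$
Now apply Lemma~\ref{lem:F} to the Hermitian dilations
$$\begin{pmatrix}0&\sT(\Delta_k)^*\\ \sT(\Delta_k)&0\end{pmatrix},$$
which have size at most $2d^3$, with $a=0$, $v=b^2/4$ and $x=Kb$. Outside an event of probability $2d^3e^{-K/2}$, we have $\|\sT(M_k)\|\leq Kb$ for all $k$. The right side of \eqref{eq:T} is then at most $8wL^2K^2\leq\theta_0$.

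For $1\leq j\leq m$, the integral to be bounded is $S(Z_k^j)=\sum_{i\leq k}S(V_i^j)$. Put $a\equiv8KL^2\theta_{j-1}$. The matrix $V_i^j$ has rank at most $r$ and norm at most $8L^2$. So \eqref{eq:S} and \eqref{eq:Vmean} give
$$0\preceq S(V_i^j)\preceq8w^2L^2I\preceq aI,\qquad\Ex_{i-1}S(V_i^j)\preceq c_iaI.$$
Apply Lemma~\ref{lem:F} with $b=a$, $v=a^2$ and $x=Ka$. Outside an event of probability $d(e/K)^K\leq de^{-K}$, we get $\|S(Z_k^j)\|\leq(K+1)a\leq\theta_j$ for all $k$.

Altogether, all times are thin outside an event of probability $(m+2)d^3e^{-K/2}$.

\medskip\noindent{\bf Step 4: the ranges of the increments are good.} Fix a projection $P$ of rank at most $r$. Let $\rho$ be the first time at which $P$ is not good, with $\rho=\infty$ if there is none. We claim that
\begin{equation}\label{eq:rho}\Pr(\rho<\tau)\leq(m+1)\,r\,w^q.\end{equation}
If $k\leq\rho$ and $k<\tau$, then both $P$ and $P_k$ are good at time $k-1$. By \eqref{eq:three} and \eqref{eq:CS},
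\begin{equation}\label{eq:cross}\|P\Gamma_kP_k\|\leq3\qquad(k\leq\rho,\ k<\tau).\end{equation}
On the event $\rho<\tau$, we have $\|Z_\rho^j(P)\|>2^{-j-1}$ for some $j$. We treat each $j$ separately, working with matrices on the range of $P$.

For $j=0$, take $W_k=P\Delta_kP$. By \eqref{eq:weak}, the hypotheses of Lemma~\ref{lem:F} hold with $a=0$ and $v=16w^2L^4$. For $k\leq\rho$ with $k<\tau$, \eqref{eq:cross} and \eqref{eq:num} give
$$\|W_k\|\leq9R+4L^2w\leq\frac1{2q}.$$
With $b=1/(2q)$ and $x=1/2$, the lemma bounds the probability of this case by $r(64\,e\,q\,w^2L^4)^q\leq rw^q$.

For $1\leq j\leq m$, take $W_k={\bf 1}_{\{k\leq\rho\}}PV_k^jP\succeq0$. This vanishes unless $k<\tau$, so \eqref{eq:cross} gives
$$\|W_k\|\leq18R^2\,2^{-j}\leq b,\qquad\text{where } b\equiv2^{-j-3}/q.$$
By \eqref{eq:Vmean} and \eqref{eq:num} we may take $a=8\sqrt w/L^4$ and $v=ab$. Let $x=2^{-j-2}$. Then $ea/x\leq\sqrt w$, and in particular $a+x\leq2^{-j-1}$. The lemma bounds the probability of this case by $r(ea/x)^{2q}\leq rw^q$. This proves \eqref{eq:rho}.

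We now pass from a fixed $P$ to the random projection $P_k$. The zero projection is always good. So \eqref{eq:dom}, Fubini's theorem and \eqref{eq:rho} give
\begin{align*}\Pr(\tau\geq k,\ P_k\text{ not good at time }k-1)&\leq c_k\int\Pr(\tau\geq k,\ P_Y\text{ not good at time }k-1)\,d\mu(Y)\\&\leq c_k\,|\mu|\,(m+1)\,r\,w^q.\end{align*}
Summing over $k$ and adding the bound of Step 3,
\begin{equation}\label{eq:tau}\Pr(\tau\leq n)\leq(m+1)\,r|\mu|\,w^q+(m+2)\,d^3e^{-K/2}.\end{equation}

\medskip\noindent{\bf Step 5: the truncations cost little.} Let $\mathcal A_k\in\sF_{k-1}$ be the event that $k\leq\tau$ and time $k-1$ is thin. Put
$$V_k\equiv\sum_{j=1}^mV_k^j,\qquad W_k\equiv{\bf 1}_{\mathcal A_k}(\Delta_k+V_k).$$
By \eqref{eq:inv}, $C_k\preceq I+W_1+\dots+W_k$ for $k<\tau$.

For $k<\tau$, \eqref{eq:CS} and \eqref{eq:three} give $\|\Gamma_kP_k\|^2\leq6L$. Hence $\|V_k\|\leq12R^2L\leq L$ for all $k$. Since $\|T_k\|\leq2R$, we also have
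$$\|W_k\|=\|\Gamma_k(T_k-B_k)\Gamma_k\|\leq12RL+4L^2w\leq L\qquad(k<\tau).$$
By \eqref{eq:Vmean} and \eqref{eq:num}, $\Ex_{k-1}V_k\preceq c_kI$. Thus $\Ex_{k-1}W_k\preceq c_kI$ and $\Ex_{k-1}V_k^2\preceq c_kLI$.

On $\mathcal A_k$, apply \eqref{eq:comp} with $P=P_Y$ and integrate. By thinness, $\|S(\Gamma_k)\|\leq2\sigma^2+\sum_j\theta_j\leq3K$. Therefore, on $\mathcal A_k$,
$$\Ex_{k-1}\Delta_k^2\preceq c_k\,\Gamma_kS(\Gamma_k^2)\Gamma_k\preceq2Lc_k\,\Gamma_kS(\Gamma_k)\Gamma_k\preceq24\,c_kKL^3I.$$
As $(\Delta_k+V_k)^2\preceq2\Delta_k^2+2V_k^2$, Lemma~\ref{lem:F} applies with $a=1$, $v=50KL^3$, $b=L$ and $x=2^{-m-1}L^2$. Using $4^m\leq K$ and $K\geq256$,
$$\frac{x^2}{2v+bx}\geq\frac{L^4/(4K)}{101KL^3}=\frac{K^2}{404}\geq\frac K2.$$
So outside an event of probability $de^{-K/2}$, we have $\|C_k\|\leq2+x\leq2^{-m}L^2$ for all $k<\tau$. Together with \eqref{eq:almost} and \eqref{eq:tau}, this proves the theorem.\end{proof}

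\section{Final remarks}\label{sec:final}

\noindent{\em Sharpness of Theorem~\ref{thm:main}.} The term $I$ on the right of \eqref{eq:main} cannot be replaced by $(1-\eps)I$ for any fixed $\eps>0$. Otherwise we could apply the proof of Theorem~\ref{thm:lifts} to two vertices joined by $\Delta$ parallel edges. This would give large $\Delta$-regular graphs that violate the Alon--Boppana bound.

\medskip\noindent{\em The order $R/\alpha$ is necessary.} Fix an integer $\ell$ with $6<\ell<1/(2\alpha)$. For each $i\leq d$, take $\ell$ independent summands that equal $\pm e_ie_i^*$ with probability $d^{-2\alpha}/(2\ell)$ for each sign, and vanish otherwise. Then $R=r=1$ and $\sigma=\sigma_*=d^{-\alpha}$. With high probability some coordinate receives $\ell$ plus signs, and then \eqref{eq:indep} fails at $s=\ell/2$.

In the same way, the order $\alpha^{-2}$ in Theorem~\ref{thm:lifts} is optimal for multigraphs. Let ${\sf G}$ be a perfect matching with every edge repeated $\Delta\geq4$ times, and put $\ell=\lceil2\sqrt\Delta\rceil$. If $n/k^\ell\to\infty$, the lift contains an edge of multiplicity at least $\ell$ with high probability. It then has a new eigenvalue of size at least $\ell-o(1)$.

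\medskip\noindent{\em What is not covered.} Some hypothesis like the smallness of $\sigma_*\sqrt r$ is needed. For a sum of $n\gg\ln d$ diagonal matrices with independent signs, $Q=nI$, while the norm has order $\sqrt{n\ln d}$. We do not claim that our hypothesis describes all cases in which the dimension can be removed. In particular, it excludes many sums of full-rank matrices. Our constants are also far from optimal, so we recover Friedman's theorem only for large degrees.

\medskip\noindent{\em Complex parameters.} For a graph, the complex values of $t$ at which \eqref{eq:IB} is singular are eigenvalues of the non-backtracking matrix. One may ask whether $I-\sum_iX_i(tI+X_i)^{-1}$ is invertible for all complex $t$ with $|t|\geq\max\{(1+\eps)\sigma,CR/\alpha\}$, in the generality of Theorem~\ref{thm:indep}. Our proof uses positivity and does not answer this.

\begin{thebibliography}{99}\small
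\bibitem{AW} R.~Ahlswede and A.~Winter. Strong converse for identification via quantum channels. {\em IEEE Trans. Inform. Theory} 48 (2002).
\bibitem{BY} Z.~D.~Bai and Y.~Q.~Yin. Limit of the smallest eigenvalue of a large dimensional sample covariance matrix. {\em Ann. Probab.} 21 (1993).
\bibitem{BBvH} A.~S.~Bandeira, M.~T.~Boedihardjo and R.~van Handel. Matrix concentration inequalities and free probability. {\em Invent. Math.} 234 (2023).
\bibitem{BavH} A.~S.~Bandeira and R.~van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. {\em Ann. Probab.} 44 (2016).
\bibitem{BKNPW} A.~S.~Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti and R.~Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982.
\bibitem{Bass} H.~Bass. The Ihara--Selberg zeta function of a tree lattice. {\em Internat. J. Math.} 3 (1992).
\bibitem{BSS} J.~Batson, D.~A.~Spielman and N.~Srivastava. Twice-Ramanujan sparsifiers. {\em SIAM J. Comput.} 41 (2012).
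\bibitem{BBK} F.~Benaych-Georges, C.~Bordenave and A.~Knowles. Spectral radii of sparse random matrices. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).
\bibitem{Bor} C.~Bordenave. A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).
\bibitem{BC} C.~Bordenave and B.~Collins. Eigenvalues of random lifts and polynomials of random permutation matrices. {\em Ann. of Math.} 190 (2019).
\bibitem{BLM} C.~Bordenave, M.~Lelarge and L.~Massouli\'e. Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. {\em Ann. Probab.} 46 (2018).
\bibitem{BvH} T.~Brailovskaya and R.~van Handel. Universality and sharp matrix concentration inequalities. {\em Geom. Funct. Anal.} 34 (2024).
\bibitem{CT} D.~Chafa\"{\i} and K.~Tikhomirov. On the convergence of the extremal eigenvalues of empirical covariance matrices with dependence. {\em Probab. Theory Related Fields} 170 (2018).
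\bibitem{CGTV} C.-F.~Chen, J.~Garza-Vargas, J.~A.~Tropp and R.~van Handel. A new approach to strong convergence. arXiv:2405.16026.
\bibitem{FO} U.~Feige and E.~Ofek. Spectral techniques applied to sparse random graphs. {\em Random Structures Algorithms} 27 (2005).
\bibitem{Fri} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. {\em Mem. Amer. Math. Soc.} 195 (2008).
\bibitem{FK} Z.~F\"uredi and J.~Koml\'os. The eigenvalues of random symmetric matrices. {\em Combinatorica} 1 (1981).
\bibitem{LvHY} R.~Lata{\l}a, R.~van Handel and P.~Youssef. The dimension-free structure of nonhomogeneous random matrices. {\em Invent. Math.} 214 (2018).
\bibitem{LLV} C.~M.~Le, E.~Levina and R.~Vershynin. Concentration and regularization of random graphs. {\em Random Structures Algorithms} 51 (2017).
\bibitem{Mel} R.~Meller. Two-sided estimates for the spectral norm of matrices with independent entries. arXiv:2612.28522.
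\bibitem{O1} R.~I.~Oliveira. Concentration of the adjacency matrix and of the Laplacian in random graphs with independent edges. arXiv:0911.0600.
\bibitem{O2} R.~I.~Oliveira. The spectrum of random $k$-lifts of large graphs (with possibly large $k$). {\em J. Comb.} 1 (2010).
\bibitem{SKZ} A.~Saade, F.~Krzakala and L.~Zdeborov\'a. Spectral clustering of graphs with the Bethe Hessian. {\em Advances in Neural Information Processing Systems} 27 (2014).
\bibitem{SW} P.~von Soosten and S.~Warzel. Random characteristics for Wigner matrices. {\em Electron. Commun. Probab.} 24 (2019).
\bibitem{SV} N.~Srivastava and R.~Vershynin. Covariance estimation for distributions with $2+\eps$ moments. {\em Ann. Probab.} 41 (2013).
\bibitem{SM} L.~Stephan and L.~Massouli\'e. Non-backtracking spectra of weighted inhomogeneous random graphs. {\em Math. Stat. Learn.} 5 (2022).
\bibitem{T11} J.~A.~Tropp. Freedman's inequality for matrix martingales. {\em Electron. Commun. Probab.} 16 (2011).
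\bibitem{T12} J.~A.~Tropp. User-friendly tail bounds for sums of random matrices. {\em Found. Comput. Math.} 12 (2012).
\bibitem{T26} J.~A.~Tropp. Comparison theorems for the extreme eigenvalues of a random symmetric matrix. arXiv:2603.04365.
\end{thebibliography}

\end{document}
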